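# The exact dimension limits for bootstrapping a maximum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simultaneous inference on a high-dimensional mean requires the law of $\sqrt n\|\bar X-\mu\|_\infty$. For bounded data we determine the dimensions $p$ in which this law can be estimated by any method. With unrestricted covariance, it can be estimated consistently if and only if $\log^3p=o(n)$, and Gaussian simulation from the sample covariance reaches this limit. If correlations are bounded away from $\pm1$, the limit is $\log^2p=o(n)$ and the minimax error is of order $\log p/\sqrt n$. Efron's bootstrap attains this rate, so it is valid in dimensions where the central limit theorem fails.

## 1. Problem and results

Let $X_1,\dots,X_n$ be i.i.d. with law $P$ and unknown mean $\mu\in\mathbb R^p$, where $n,p\ge2$. Put
$$T=\sqrt n\,\|\bar X-\mu\|_\infty,\qquad F_P(t)=\mathbb P(T\le t),\qquad L=\log(np),\qquad \eta=L^{3/2}/\sqrt n .$$
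Fix $\sigma\in(0,1/4]$ and $\kappa\in(0,1]$. We consider two classes:

- $\mathcal P$: all laws on $[-1,1]^p$ whose coordinates have variance at least $\sigma^2$.
- $\mathcal P_\kappa$: the laws in $\mathcal P$ with $|\mathrm{corr}(X_{1j},X_{1k})|\le1-\kappa$ for $j\ne k$.

Both allow singular covariance matrices. For an estimator $\hat F$ and a class $\mathcal Q$, define
$$r(\hat F,\mathcal Q)=\sup_{P\in\mathcal Q}\sup_t\,\mathbb E|\hat F(t)-F_P(t)|,\qquad \mathcal R(\mathcal Q)=\inf_{\hat F}r(\hat F,\mathcal Q).$$
Let $\hat F^{\rm G}$ be the conditional distribution function of $\|N(0,\hat\Sigma)\|_\infty$, where $\hat\Sigma$ is the sample covariance with divisor $n$. Let $\hat F^{\rm E}=F_{P_n}$ be Efron's bootstrap, where $P_n$ is the empirical law. Constants, including those in $\lesssim$, depend only on $\sigma,\kappa$.

### Previous results

Building on Chernozhukov, Chetverikov and Kato [4], Chang, Zheng, Zhou and Zhou [3] calibrate maximum-type tests by simulating from a fitted law whose covariance need only be accurate entrywise. They prove validity for $\log p=o(n^{1/7})$. We ask how far this idea can go, and whether any other method goes further.

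*Gaussian approximation.* It was conjectured in [5] that $\log^3p=o(n)$ suffices. For eigenvalues bounded below, Chernozhukov, Chetverikov and Koike [7] proved the rate $\eta\log n$, with bootstrap analogues. They also showed that order $\eta$ is unavoidable for Gaussian approximation, even with independent coordinates. Aronow and Lopatto [1] removed the factor $\log n$.

For unrestricted covariance, recent bounds are due to Gao and Zhang [10], Lopes and Masini [13], and Chernozhukov, Chetverikov, Kato and Koike [6]. The best is $\eta\sqrt{\log n}$ [6], which improves to $\eta$ under a correlation gap.

*Beyond Gaussian approximation.* Deng and Zhang [9] proposed that bootstraps matching third moments should tolerate larger $p$. The dimension range they proved was later reached by Gaussian approximation itself, as discussed by Koike [11], who proves second-order accuracy under a Stein-kernel assumption. Das and Lahiri [8] obtained the Gaussian threshold $\log^2p=o(n)$ for independent symmetric coordinates.

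I know of no bootstrap theorem for general skewed, dependent data beyond $\log p\asymp n^{1/3}$, and no lower bound for this problem that applies to all procedures.

### New results

**Theorem 1 (unrestricted covariance).** We have
$$r(\hat F^{\rm G},\mathcal P)\lesssim\min\{\sqrt\eta,\ \eta\sqrt{\log n}\}.$$
For $p\ge n\ge n_0$, we have $\mathcal R(\mathcal P)\gtrsim\min\{1,\eta\}$.

**Theorem 2 (correlation gap).** For $P\in\mathcal P_\kappa$ and all $t,u\ge0$,
$$\mathbb P\Big(|\hat F^{\rm E}(t)-F_P(t)|>C(1+u)\frac{L}{\sqrt n}\Big)\le2e^{-u^2}+Ce^{-cn}.$$
For $p\ge n\ge n_0$,
$$\mathcal R(\mathcal P_\kappa)\asymp r(\hat F^{\rm E},\mathcal P_\kappa)\asymp\min\{1,\log p/\sqrt n\}.$$
The lower bound holds even for uncorrelated coordinates.

Thus, as $n\to\infty$, **consistent estimation is possible over $\mathcal P$ exactly when $\log^3p=o(n)$, and over $\mathcal P_\kappa$ exactly when $\log^2p=o(n)$.**

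In these ranges the atoms of $F_P$ vanish uniformly, by (2) and (11) below. The usual quantile-grid argument then gives consistency in Kolmogorov distance, and hence asymptotically exact simultaneous confidence intervals.

The first threshold needs a new Gaussian comparison, because the bound $\eta\sqrt{\log n}$ does not reach it.

**Theorem 3.** Let $\xi_i$ be i.i.d. centered vectors in $\mathbb R^d$, $d\ge2$, with covariance $\Sigma$ and $\|\xi_i\|_\infty\le\delta$. Let $z_i\equiv1$, or let the $z_i$ be i.i.d. $N(0,1)$ and independent of the $\xi_i$. Put $W_n=\sum_{i\le n} z_i\xi_i$ and let $G\sim N(0,n\Sigma)$. For every $x\in\mathbb R^d$,
$$\big|\mathbb E\max_j(x+W_n)_j-\mathbb E\max_j(x+G)_j\big|\le C\delta\log d,\tag{1}$$
with $C$ absolute. If also $\delta\le2$ and all $\Sigma_{jj}\ge\sigma^2$, then
$$\sup_{A\text{ rectangle}}|\mathbb P(W_n\in A)-\mathbb P(G\in A)|\lesssim(\log^3d/n)^{1/4}.\tag{2}$$

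This proves the dimension conjecture of [5] for bounded i.i.d. vectors with arbitrary covariance.

Both thresholds are exact, as is the rate in Theorem 2. The rate in Theorem 1 is determined only up to a factor of at most $\sqrt{\log n}$. Unbounded data and studentized statistics are not treated.

### Quoted tools

We use the Hoeffding, McDiarmid and Efron–Stein inequalities [2], Prékopa's theorem, and the following results.

- **Nazarov's inequality** [5, Lemma A.1]. If $G\in\mathbb R^d$ is centered Gaussian with variances at least $s^2$, then $\mathbb P(G\le b+h\mathbf 1)-\mathbb P(G\le b)\le Ch\sqrt{\log d}/s$ for all $b$ and $h>0$.
- **[6, Corollary 1], rescaled.** Let $\xi_i\in\mathbb R^p$ be independent and centered, with $\|\xi_i\|_\infty\le2$ and $n^{-1}\sum_i\mathbb E\xi_{ij}^2\ge\sigma^2/2$. Rectangle probabilities of $n^{-1/2}\sum\xi_i$ are within $C\eta\sqrt{\log n}$ of those of the matching Gaussian. This is used only for the term $\eta\sqrt{\log n}$ in Theorem 1.
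- **Convex Poincaré inequality** [2, Chapter 3]. A convex $K$-Lipschitz function of independent $[0,1]$-valued variables has variance at most $K^2$.

## 2. The lower bounds

In this section $p\ge n\ge n_0$. We may assume that estimators take values in $[0,1]$.

**Lemma 4.** Let $V_1,\dots,V_N$, $N\ge 2$, be i.i.d. with a symmetric log-concave density, and let $\mathbb P(|V_1|>t_*)=1/N$. For $u>0$,
$$\mathbb P\big(\big|\max_j|V_j|-t_*\big|>ut_*\big)\le2N^{-u}.$$

*Proof.* The function $-\log\mathbb P(|V_1|>t)$ is convex, vanishes at $0$, and equals $\log N$ at $t_*$. So the upper tail is at most $N\cdot N^{-1-u}$. For $u\le1$, the lower tail is at most $(1-N^{u-1})^N\le e^{-N^u}\le N^{-u}$. ∎

We also use a pigeonhole fact. If $Y$ lies in an interval of length $w$ with probability at least $1/2$, then for $h>0$,
$$\mathbb P(s<Y\le s+h)\ge\tfrac16\min\{1,h/w\}\quad\text{for some }s.\tag{3}$$

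### 2.1 The lower bound in Theorem 1

We use two moment-matched priors, in the tradition of [12]. The priors differ only on rare outcomes that the sample misses, yet these outcomes shift $T$.

**The priors.** Put $m=\lfloor\frac12\min\{\log p,n^{1/3}\}\rfloor$ and $k=\lfloor m/100\rfloor$, so that $m\ge\frac13\log n$. Let $\nu_0$ be uniform on $\{\pm1\}^m$.

Apply Carathéodory's theorem to the multilinear monomials of degrees $1,\dots,k$. It gives a law $\nu_1$ with the same $k$-coordinate marginals as $\nu_0$, whose support $\mathcal C$ satisfies
$$|\mathcal C|\le\sum_{i\le k}\binom mi\le2^{0.09m}.$$
Let $\mathcal U$ be the set of points within Hamming distance $k$ of $\mathcal C\cup-\mathcal C$. Then $\mathcal U=-\mathcal U$ and $|\mathcal U|\le2^{1+0.18m}$.

Call $\theta$ *far* if its distance from $\mathcal U$ exceeds $m/8$. A Hamming ball of radius $m/8$ has at most $2^{0.55m}$ points, so $\nu_0(\text{far})\ge1/2$.

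**The model.** Let $\lambda\le1/2$ be a small absolute constant. Draw a label $A$ with $\mathbb P(A=a)=\lambda/n$ for $1\le a\le m$, and $A=0$ otherwise. Independently, draw $\varepsilon_1,\dots,\varepsilon_{2^m}$ i.i.d. uniform on $[-1,1]$. For $\theta\in\{\pm1\}^m$, let $P_\theta$ be the law of the vector with coordinates
$$X_{(j,u)}=\tfrac12\big(\varepsilon_j+u_A\theta_A1_{A\ne0}\big),\qquad j\le2^m,\ u\in\mathcal U.$$
There are at most $4^m\le p$ coordinates. Repeat one of them to reach dimension $p$. Every variance is at least $1/12$, so $P_\theta\in\mathcal P$.

In a sample of size $n$, let $N_a$ count the occurrences of label $a\ge1$. Put $K=\sum_aN_a$ and $V_j=\sum_i\varepsilon_{ij}$. Choose $\lambda$ so small that
$$\mathbb P(K>k)\le(100e\lambda)^{m/100}\le1/n .$$
Since $\mathcal U$ is symmetric,
$$2\sqrt n\,T=\max_j|V_j|+\max_{u\in\mathcal U}\sum_au_a\theta_a(N_a-\lambda)\ \le\ Y:=\max_j|V_j|+\sum_a|N_a-\lambda| .$$
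The law of $Y$ does not depend on $\theta$.

**Separation.** The maximizer over all of $\{\pm1\}^m$ is $u^*_a=\theta_a\,\mathrm{sign}(N_a-\lambda)$. It differs from $-\theta$ in at most $K$ places. On the event $K\le k$, this has two consequences.

- If $\theta\in\mathcal C$, then $u^*\in\mathcal U$, so $2\sqrt nT=Y$.
- If $\theta$ is far, every $u\in\mathcal U$ differs from $u^*$ in at least $m/10$ places. Each difference costs at least $2\lambda$. So $2\sqrt nT\le Y-h$, where $h=\lambda m/5$.

For $t=s/(2\sqrt n)$ it follows that
$$\int F_{P_\theta}(t)\,d\nu_0-\int F_{P_\theta}(t)\,d\nu_1\ge\tfrac12\mathbb P(s<Y\le s+h)-2/n .$$

Apply Lemma 4 with $N=2^m$. Hoeffding's inequality gives $t_*\lesssim\sqrt{nm}$. When $K\le k$, we also have $\sum_a|N_a-\lambda|\le m\le\sqrt{n/m}$. So, with probability at least $1/2$, $Y$ lies in a fixed interval of length $C\sqrt{n/m}$. By (3), some $s$ satisfies
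$$\mathbb P(s<Y\le s+h)\gtrsim m^{3/2}/\sqrt n\asymp\min\{1,\eta\}.$$

**Indistinguishability.** The labels and the $\varepsilon_{ij}$ are independent of $\theta$. Given them, the data depend on at most $K$ coordinates of $\theta$. Hence the two mixture laws of the data are within total variation distance $\mathbb P(K>k)\le1/n$.

The two mixture means of $\hat F(t)$ therefore differ by at most $1/n$, and
$$2r(\hat F,\mathcal P)\ge c\min\{1,\eta\}-3/n .$$
Since $\eta\ge n^{-1/2}$, this proves the bound. ∎

### 2.2 The lower bound in Theorem 2

Let $\varepsilon$ be uniform on $[-1,1]^p$. Let $R\in[1/2,3/4]$ be independent of it, where $\log R$ has a fixed density whose square root is $C^1$ on $\mathbb R$. Let $P_0$ and $P_1$ be the laws of $R\varepsilon$ and $e^hR\varepsilon$, with $h=c/\sqrt n$. Both have uncorrelated coordinates and lie in $\mathcal P_\kappa$.

Their squared Hellinger distance is $O(h^2)$. For small $c$, the two sample laws are therefore within total variation distance $1/2$. Also $F_{P_1}(t)=F_{P_0}(e^{-h}t)$. The two-point bound gives
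$$\mathcal R(\mathcal P_\kappa)\ge\tfrac14\sup_s\mathbb P_0(s<\log T\le s+h).\tag{4}$$

We show that $\log T$ is concentrated. Put $\ell=\min\{n,\log p\}$ and $\phi(r)=\mathbb E\|\sum_ir_i\varepsilon_i\|_\infty$. This is a norm on $\mathbb R^n$, nondecreasing in each $|r_i|$. Hoeffding's inequality and $\phi(r)\le\|r\|_1$ give $\phi(r)\lesssim\sqrt\ell\,\|r\|_2$.

Moreover $\phi(\mathbf 1)\gtrsim\sqrt{n\ell}$. To see this, split the indices into $k=\min\{n,\lfloor\log_2p\rfloor\}$ blocks, each of size at least $\lfloor n/k\rfloor$. With probability at least $1/2$, some coordinate has all its block sums positive. The signs of the block sums are independent of their magnitudes, so $\phi(\mathbf 1)\gtrsim k\sqrt{n/k}$.

Hence $\Phi=\phi(R_1,\dots,R_n)$ satisfies $\Phi\gtrsim\sqrt{n\ell}$. The convex Poincaré inequality gives $\operatorname{Var}\Phi\lesssim\ell$. Thus $\Phi/\mathbb E\Phi=1+O_{\mathbb P}(n^{-1/2})$.

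Conditionally on the $R_i$, the variable $\sqrt nT$ has mean $\Phi$, and Lemma 4 applies to it. So $\sqrt nT/\Phi=1+O_{\mathbb P}(1/\log p)$.

Therefore, with probability at least $1/2$, $\log T$ lies in a fixed interval of length $C(n^{-1/2}+1/\log p)$. Now (3) and (4) give $\mathcal R(\mathcal P_\kappa)\gtrsim\min\{1,\log p/\sqrt n\}$. ∎

## 3. Upper bounds for unrestricted covariance

### 3.1 Proof of Theorem 3

We control Taylor remainders through log-concavity of first derivatives, an idea used for facet functions in [13]; see also [10]. The new step absorbs these remainders by optimizing over shifts of the coordinates. It resembles inf-convolution in the theory of viscosity solutions.

Scale so that $\delta=1$. Let $\beta\le1/16$ be a small absolute constant, and define
$$V_0(x)=\beta^{-1}\log\sum_je^{\beta x_j},\qquad V_s(x)=\mathbb EV_0(x+G_s),\quad G_s\sim N(0,s\Sigma).$$
For probability vectors, write $H^2(u,u')=\sum_j(\sqrt{u_j}-\sqrt{u_j'})^2$. Put $\zeta=z_1\xi_1$.

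**Lemma 5.** If $\beta$ is small enough, then for every $V=V_s$ and every $y$,
$$\big|\mathbb EV(y+\zeta)-V(y)-\tfrac12\langle\Sigma,\nabla^2V(y)\rangle\big|\le\beta^{-1}\,\mathbb EH^2\big(\nabla V(y),\nabla V(y+\zeta)\big).$$

*Proof.* The functions $\partial_jV$ are positive and sum to $1$. They are log-concave, by Prékopa's theorem and the formula $\partial_jV_0=e^{\beta x_j-\beta V_0}$. A shift by $v$ changes each of them by a factor of at most $e^{2\beta\|v\|_\infty}$.

Put $u_j=\partial_jV(y)$ and $a_j=\nabla\log\partial_jV(y)$, and define
$$I(v)=\sum_ju_j(a_j\cdot v)^2,\qquad R_j(v)=\partial_jV(y+v)-u_j-u_j\,a_j\cdot v .$$
Log-concavity gives $R_j(v)\le u_j(e^{a_j\cdot v}-1-a_j\cdot v)$. Also $\sum_jR_j(v)=0$ and $|a_j\cdot v|\le2\beta\|v\|_\infty$. Therefore
$$\sum_j|R_j(v)|=2\sum_jR_j(v)_+\le e^{2\beta\|v\|_\infty}I(v).\tag{5}$$

The left side in the lemma equals $|\mathbb E\int_0^1\sum_j\zeta_jR_j(\tau\zeta)\,d\tau|$. By (5), it is at most $\mathbb E[|z_1|^3e^{|z_1|/8}]\,\mathbb EI(\xi_1)$.

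For the right side, let $\|v\|_\infty\le1$ and $u'=\nabla V(y+v)$. Expanding the square and using (5),
$$\sum_j\frac{(u'_j-u_j)^2}{u_j}\ge I(v)-4\beta\sum_j|R_j(v)|\ge\tfrac12I(v).$$
Since $(\sqrt{u_j}+\sqrt{u'_j})^2\le5u_j$, we get $H^2(u,u')\ge I(v)/10$. So the right side is at least $(10\beta)^{-1}\mathbb E[z_1^21_{|z_1|\le1}]\,\mathbb EI(\xi_1)$. This dominates the left side for small $\beta$. ∎

**Optimizing the shifts.** With $q$ ranging over probability vectors, define
$$V_s^+(x)=\min_qV_s(x-\beta^{-1}\log q),\qquad V_s^-(x)=\max_qV_s(x+\beta^{-1}\log q).$$
Monotonicity and the uniform choice of $q$ give
$$V_s-\beta^{-1}\log d\le V_s^-\le V_s\le V_s^+\le V_s+\beta^{-1}\log d.\tag{6}$$

The minimum is attained in the interior of the simplex, because the objective tends to infinity at the boundary. The maximum is attained on the closed simplex, where $q_j=0$ means that coordinate $j$ is deleted. In that case we work with the remaining coordinates, to which Lemma 5 applies equally.

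Let $\epsilon$ be the reciprocal of a large integer, and put $V=V_{s+\epsilon}$. Take $q$ optimal for $V^\pm_{s+\epsilon}(x)$, and set $y=x\mp\beta^{-1}\log q$. The Lagrange condition says that $\partial_jV(y)/q_j$ is constant. Hence $\nabla V(y)=q$.

Given a jump $\zeta$, put $u'=\nabla V(y+\zeta)$. We choose a new vector $q'$ and set $y'=x+\zeta\mp\beta^{-1}\log q'$.

In the $+$ case take $q'_j\propto\sqrt{q_ju'_j}$. Jensen's inequality for the logarithm gives
$$V(y')-V(y+\zeta)\le\beta^{-1}\log\sum_j\frac{u'_jq_j}{q'_j}=2\beta^{-1}\log\sum_j\sqrt{q_ju'_j}\le-\beta^{-1}H^2(q,u').$$
In the $-$ case take $q'=u'$. Convexity of $V$ gives
$$V(y')-V(y+\zeta)\ge\beta^{-1}\sum_ju'_j\log(u'_j/q_j)\ge\beta^{-1}H^2(q,u').$$
By Lemma 5, in the respective cases,
$$\pm\big[\mathbb EV(y')-V(y)-\tfrac12\langle\Sigma,\nabla^2V(y)\rangle\big]\le0.\tag{7}$$

**Iteration.** The heat equation gives $V_s=V-\frac\epsilon2\langle\Sigma,\nabla^2V\rangle+O(\epsilon^2)$. Here the constant may depend on $d$, but not on $s$ or the argument. Let $B$ be an independent Bernoulli$(\epsilon)$ variable. Using $q$ when $B=0$ and $q'$ when $B=1$, (7) yields
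$$\mathbb EV_s^+(x+B\zeta)\le(1-\epsilon)V_s(y)+\epsilon\,\mathbb EV_s(y')\le V^+_{s+\epsilon}(x)+O(\epsilon^2).$$
The reverse inequalities hold for $V^-$.

Iterate $n/\epsilon$ times, then use (6) and $0\le V_0-\max\le\beta^{-1}\log d$. For an independent $K\sim\mathrm{Bin}(n/\epsilon,\epsilon)$, this gives
$$|\mathbb E\max(x+W_K)-\mathbb E\max(x+G)|\le2\beta^{-1}\log d+O(n\epsilon).$$

It remains to replace $K$ by $n$. Let $b_k=\mathbb E\max(x+W_k)$. Jensen's inequality gives $b_k\ge b_{k-1}$. Evaluating at a maximizing coordinate of $x+W_k$ and using exchangeability gives
$$b_k-b_{k-1}\le\mathbb E\|W_k\|_\infty/k\le C\sqrt{(\log d)/k}.$$
So $\mathbb E|b_K-b_n|\le C\sqrt{\log d}\;\mathbb E|\sqrt K-\sqrt n|\le C\sqrt{\log d}$. Letting $\epsilon\to0$ proves (1).

**Rectangles.** Write a closed rectangle as $\{M\le0\}$, where $M$ is a maximum of at most $2d$ shifted signed coordinates. Evaluate $M$ at $W_n/\sqrt n$ and at $G/\sqrt n$. Adjoin a zero coordinate and apply (1). The two versions of $\varphi(t)=\mathbb E\max(M,t)$ then differ by at most $C\log d/\sqrt n$. For each version,
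$$\mathbb P(M\le t)\le\frac{\varphi(t+h)-\varphi(t)}h\le\mathbb P(M\le t+h).$$
By Nazarov's inequality, the two rectangle probabilities differ by at most
$$C\Big(\frac{\log d}{h\sqrt n}+h\sqrt{\log d}\Big).$$
Taking $h=(\log d/n)^{1/4}$ proves (2). Other rectangles follow by taking limits. ∎

### 3.2 The upper bound in Theorem 1

Assume $\eta\le1$, and put $\rho=\min\{\sqrt\eta,\eta\sqrt{\log n}\}$. Let $\xi_i=X_i-\mu$ and $M=\|n^{-1/2}\sum z_i\xi_i\|_\infty$, with independent standard normal $z_i$. Let $\mathcal G$ be the event that all sample variances are at least $\sigma^2/2$. Hoeffding's inequality gives $\mathbb P(\mathcal G^c)\lesssim e^{-cn}$.

Given the data, $n^{-1/2}\sum z_i\xi_i$ is the sum of an $N(0,\hat\Sigma)$ vector and an independent standard normal multiple of $\bar\xi$. By Nazarov's inequality,
$$\mathbb E|\hat F^{\rm G}(t)-\mathbb P(M\le t\mid X)|\lesssim\sqrt L\,\mathbb E\|\bar\xi\|_\infty+e^{-cn}\lesssim L/\sqrt n .$$

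**Bias.** We have $|\mathbb P(M\le t)-F_P(t)|\lesssim\rho$. The bound $\sqrt\eta$ follows from (2), applied with both choices of multipliers. For the other bound, let $s_i$ be independent random signs. Apply [6] to $\sum s_i\xi_i$ given the data on $\mathcal G$, then to $\sum s_i\xi_i$ unconditionally, and then to $\sum\xi_i$.

**Variance.** Let $\chi$ equal $1$ below $t$ and $0$ above $t+1/n$, and be linear in between. Put $\Psi=\mathbb E[\chi(M)\mid X]$. On $\mathcal G$, it is within $C\sqrt L/n$ of $\mathbb P(M\le t\mid X)$. Let $\Psi_i$ be $\Psi$ with $\xi_i$ replaced by $0$.

For Lipschitz $g$ and $z\sim N(0,1)$, Fubini's theorem gives $\mathbb Eg(z)-g(0)=\mathbb E[g'(z)m(z)]$. Here $m$ is the odd extension of Mills' ratio, which is bounded. Apply this identity in each $z_i$. For every unit vector $a\in\mathbb R^n$,
$$\Big|\sum_ia_i(\Psi-\Psi_i)\Big|\le n\,\mathbb E\Big[1_{t\le M\le t+1/n}\,\Big\|n^{-1/2}\sum_ia_im(z_i)\xi_i\Big\|_\infty\ \Big|\ X\Big].$$

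On $\mathcal G$, the indicator has conditional mean at most $C\sqrt L/n$. By Hoeffding's inequality, the expected excess of the norm over $C\sqrt{L/n}$ is at most $n^{-2}$. Hence $\sum_i(\Psi-\Psi_i)^2\lesssim L^2/n$ on $\mathcal G$.

The Efron–Stein inequality now gives $\operatorname{Var}\Psi\lesssim L^2/n$. The risk is therefore at most $C(\rho+L/\sqrt n)\lesssim\rho$. ∎

## 4. Smoothness without a central limit theorem

From now on assume that $n$ is large and $L\le\sqrt n$. Otherwise the upper bound in Theorem 2 is trivial. Set $\beta=n^{1/4}$, fix $t\ge0$, and take the logistic smoothing (compare [6])
$$f(x)=\Big(1+\sum_{j\le p}\big[e^{\beta(x_j-t)}+e^{\beta(-x_j-t)}\big]\Big)^{-1}.$$
Call a centered vector $\xi\in\mathbb R^p$ *regular* if $\|\xi\|_\infty\le2$, its variances are at least $\sigma^2/2$, and its correlations are at most $1-\kappa/2$ in absolute value.

**Proposition 6.** Let $W=n^{-1/2}\sum_{i\le m}\xi_i$, where the $\xi_i$ are i.i.d. and regular and $n/10\le m\le n$. Put $\psi(y)=\mathbb Ef(W+y)$. For all $y$:

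1. $|\mathbb P(\|W+y\|_\infty\le t)-\psi(y)|\lesssim L/\sqrt n$.
2. $|D^r\psi(y)[h_1,\dots,h_r]|\lesssim L\beta^{r-2}\prod_i\|h_i\|_\infty$ for $r=2,4$.

*Proof.* Let $d=2p$, $\zeta_i=(\xi_i,-\xi_i)$, and $Y=(W+y-t\mathbf 1,\,-W-y-t\mathbf 1)$. Write $\bar j$ for the index paired with $j$, so that $Y_j+Y_{\bar j}=-2t$. Adjoin $Y_0=0$ and $\zeta_{i0}=0$.

Write $\Gamma=\operatorname{Cov}\zeta_1$ as a Gram matrix $\Gamma_{jk}=\langle v_j,v_k\rangle$, with $v_0=0$. Regularity gives
$$|v_j|\le2,\qquad|v_j-v_k|\ge c\ \ (j\ne k),\qquad|v_j\wedge v_k|\ge c\ \ (j,k\ge1,\ k\notin\{j,\bar j\}).$$

**Step 1: an approximate Stein identity.** Suppose that a bounded vector field $g$, a matrix field $A$, and functions $g^*,w$ satisfy
$$\|g(x+h)\|_1\le g^*(x),\qquad\|g(x+h)-g(x)-A(x)h\|_1\le w(x)/\sqrt n$$
whenever $\|h\|_\infty\le2/\sqrt n$. Then
$$|\mathbb E\langle\Gamma,A(Y)\rangle|\lesssim\sqrt L\,\mathbb Eg^*(Y)+\mathbb Ew(Y)+n^{-1}\sup\|g\|_1 .\tag{8}$$

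To prove this, add one independent summand. Put $S=n^{-1/2}\sum_{i\le m+1}\zeta_i$ and $Y'=Y+\zeta_{m+1}/\sqrt n$. Exchangeability and centering give
$$\mathbb E[S\cdot g(Y')]=\frac{m+1}{\sqrt n}\,\mathbb E\big[\zeta_{m+1}\cdot(g(Y')-g(Y))\big]=\frac{m+1}n\big(\mathbb E\langle\Gamma,A(Y)\rangle+O(\mathbb Ew(Y))\big).$$
Hoeffding's inequality gives $\mathbb E(\|S\|_\infty-C\sqrt L)_+\le1/n$. This bounds the left side and proves (8).

**Step 2: two moment bounds.** Let $\mathcal J$ be $\{0,\dots,d\}$ or $\{1,\dots,d\}$, and let $0<\lambda\le\sqrt n$. Let $\pi_j(x)\propto e^{\lambda x_j}$ be probability weights on $\mathcal J$. Let $\bar v$ and $K$ be the mean and covariance of $v_j$ under $\pi$. Define
$$q=1-\sum_j\pi_j^2,\qquad \Delta=(\operatorname{tr}K)^2-\operatorname{tr}K^2 .$$
Separation of the $v_j$ gives $\operatorname{tr}K\asymp q$. A shift of size at most $2/\sqrt n$ changes $q=\sum_{j\ne k}\pi_j\pi_k$ by a bounded factor.

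Call a sum $\sum\pi_{j_1}\cdots\pi_{j_r}a_{j_1\dots j_r}$ of bounded degree *off-diagonal* if its vector coefficients are bounded in $\ell_1$ and vanish when all indices agree. Such a sum has $\ell_1$ norm $O(q)$. We have
$$D\pi_j[h]=\lambda\sum_k\pi_j\pi_k(h_j-h_k).$$
So differentiating $\pi$, or an off-diagonal sum, in direction $h$ gives $\lambda\|h\|_\infty$ times an off-diagonal sum. For either kind of field, we may therefore take $A=Dg$ and $w=C\lambda^2q/\sqrt n$ in (8).

First take $g=\pi$, for which $\langle\Gamma,Dg\rangle=\lambda\operatorname{tr}K$. Then (8) gives $\lambda\mathbb Eq\lesssim\sqrt L+\lambda^2\mathbb Eq/\sqrt n$. For a small constant $c_0\le1$ the last term can be absorbed, and
$$\mathbb Eq(Y)\lesssim\sqrt L/\lambda\qquad(\lambda\le c_0\sqrt n).\tag{9}$$

Next take the off-diagonal field
$$g_j=\pi_j\operatorname{tr}K-\pi_j\langle v_j-\bar v,\bar v\rangle=\sum_{k,l}\pi_j\pi_k\pi_l\big(\tfrac12|v_k-v_l|^2-\langle v_j-v_k,v_l\rangle\big).$$
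Let $U(z)=\lambda^{-1}\log\sum_je^{\lambda(x_j+\langle v_j,z\rangle)}$. With the correspondingly shifted weights, $\nabla U=\bar v$ and $\nabla^2U=\lambda K$. Since $\sum_jg_jv_j=(\operatorname{tr}K)\bar v-K\bar v$,
$$\langle\Gamma,Dg\rangle=\lambda^{-1}\operatorname{div}\big[(\operatorname{tr}\nabla^2U)\nabla U-\nabla^2U\,\nabla U\big]_{z=0}=\lambda\Delta ,$$
because the third derivatives cancel. Now (8) and (9) give $\lambda\mathbb E\Delta\lesssim L/\lambda+\lambda\sqrt{L/n}$. Hence
$$\mathbb E\Delta(Y)\lesssim L/\lambda^2\qquad(\lambda\le\beta).\tag{10}$$

**Step 3: near ties are rare.** We need two lower bounds for $\Delta$.

(a) *If $\max_j\pi_j\le c_1$, a small constant, then $\Delta\ge c$.* By separation and boundedness, only a bounded number of the $v_j$ lie within a small fixed distance of any given line. So the mean squared distance under $\pi$ to every line is at least a positive constant. The minimum over lines equals $\operatorname{tr}K-\|K\|_{\rm op}$, and $\Delta\ge(\operatorname{tr}K-\|K\|_{\rm op})^2$.

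(b) *If $0\in\mathcal J$, $j,k\ge1$ and $k\notin\{j,\bar j\}$, then $\Delta\ge c\,\pi_0\pi_j\pi_k$.* This follows from the identity
$$3\Delta=\sum_{i,j,k}\pi_i\pi_j\pi_k\,|(v_j-v_i)\wedge(v_k-v_i)|^2 .$$

Let $M=\max_{j\ge1}Y_j$, and let $J$ be the first index attaining it. Let $D=M-\max_{j\ge1,\,j\ne J}Y_j$. We claim that
$$\mathbb P(|M|\le\epsilon)+\mathbb P(D\le\epsilon)\lesssim\epsilon\sqrt L\qquad(\epsilon\ge n^{-1/2}),\tag{11}$$
$$\mathbb P(|M|\le\epsilon,\ D\le\epsilon)\lesssim\epsilon^2L\qquad(\epsilon\ge1/\beta).\tag{12}$$

On either event in (11), the two largest coordinates in one of the sets $\mathcal J$ are within $\epsilon$ of each other. With $\lambda=c_0/\epsilon$, this forces $q\ge c$. So (9) gives (11).

On the event in (12), some $k\ge1$ with $k\notin\{J,\bar J\}$ has $Y_k\ge M-\epsilon$. This is immediate unless the runner-up is $\bar J$. In that case $-t=(Y_J+Y_{\bar J})/2\ge M-\epsilon$, and every other pair contains a coordinate that is at least $-t$.

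Take $\lambda=1/\epsilon$ and $0\in\mathcal J$. Then $\pi_0,\pi_J,\pi_k\ge e^{-2}\max_j\pi_j$. One of (a) and (b) gives $\Delta\ge c$, so (10) gives (12).

Now put
$$\Theta=\sum_{j\ge1,\,j\ne J}e^{\beta(Y_j-M)},\qquad\Lambda=\min\{1,\Theta e^{-\beta|M|}\}.$$
Apply (a) and (10) with $\mathcal J=\{1,\dots,d\}$ and $\lambda=\beta/2$. Outside an event of probability $CL/\beta^2$, we have $\sum_{j\ge1}e^{\beta(Y_j-M)/2}\le1/c_1$, and hence $\Theta\le e^{-\beta D/2}/c_1$. Summing (11) and (12) over $\epsilon=1/\beta,2/\beta,\dots$ against exponential weights gives
$$\mathbb Ee^{-\beta|M|}\lesssim\sqrt L/\beta,\qquad\mathbb E\Lambda\lesssim L/\beta^2 .\tag{13}$$

**Step 4: derivatives.** Take $\lambda=\beta$ and $\mathcal J=\{0,\dots,d\}$, so that $f(W+y)=\pi_0(Y)$. With $z=e^{\beta M}$ and $Z=z(1+\Theta)$, we have $\pi_0=1/(1+Z)$. Moreover,
$$\tau:=\pi_0\sum_{j\ne k;\ j,k\ge1}\pi_j\pi_k\le\frac{Z^2-z^2}{(1+Z)^3}\le2\Lambda,\qquad0\le\frac1{1+z}-\pi_0\le\Lambda.\tag{14}$$

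Consider derivatives in the coordinates $j\ge1$. By the chain rule, $\partial_{j_1}\cdots\partial_{j_r}\pi_0$ is $\beta^r\pi_0$ times a sum over partitions of $\{1,\dots,r\}$, with bounded coefficients. Each block contributes a factor $\pi_j$ if all its indices equal $j$, and zero otherwise. So for $1\le r\le5$,
$$\sum_{j_1,\dots,j_r}|\partial_{j_1\cdots j_r}\pi_0|\lesssim\beta^rq,\qquad\sum_{\text{not all equal}}|\partial_{j_1\cdots j_r}\pi_0|\lesssim\beta^r\tau .$$

For the diagonal terms, let $s_j$ be the sign of $\mathbb E\partial_j^r\pi_0(Y)$, and take $g_j=s_j\partial_j^{r-1}\pi_0/\Gamma_{jj}$. Then
$$\langle\Gamma,Dg\rangle=\sum_js_j\partial_j^r\pi_0+O(\beta^r\tau).$$
Since $\beta^2=\sqrt n$, both $g^*$ and $w$ may be taken to be $C\beta^{r-1}q$. By (8), (9), (13) and (14),
$$\sum_{j_1,\dots,j_r}|\mathbb E\partial_{j_1\cdots j_r}\pi_0(Y)|\lesssim L\beta^{r-2}\qquad(r=2,4).$$
This proves part 2.

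**Step 5: removing the smoothing.** Let $\varrho(u)=1_{u\le0}-(1+e^{\beta u})^{-1}$. By (13) and (14), it suffices to prove $|\mathbb E\varrho(M)|\lesssim L/\sqrt n$.

The function $R(u)=\beta^{-1}\log(1+e^{-\beta|u|})$ is Lipschitz, and $R'=\varrho$ away from $0$. There, $\beta|R|$, $|\varrho|$ and $\beta^{-1}|\varrho'|$ are all at most $e^{-\beta|u|}$.

Let $\omega_j\propto e^{\beta x_j}$ be probability weights on $\{1,\dots,d\}$. Regard $M,J,D$ as functions of $x$, and take
$$g_j=\frac{R(M)\omega_j}{\Gamma_{jj}},\qquad A_{jk}=\frac{\varrho(M)\omega_j1_{k=J}+R(M)\partial_k\omega_j}{\Gamma_{jj}} .$$
The field $g$ is $O(1)$-Lipschitz from $\ell_\infty$ to $\ell_1$, and $\|Ah\|_1\lesssim\|h\|_\infty$.

If $\min\{|M|,D\}>5/\sqrt n$, an allowed increment changes neither $J$ nor the sign of $M$, so Taylor's theorem applies. We may therefore take
$$g^*=C\beta^{-1}e^{-\beta|M|},\qquad w=C\,1_{\min\{|M|,D\}\le5/\sqrt n}+C\beta e^{-\beta|M|}/\sqrt n .$$
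By (8), (11) and (13), $|\mathbb E\langle\Gamma,A(Y)\rangle|\lesssim L/\sqrt n$.

Finally, $\sum_{j,k}|\partial_k\omega_j|\le4\beta(1-\omega_J)$ and $1-\omega_J=\Theta/(1+\Theta)$. Hence
$$\langle\Gamma,A\rangle=\varrho(M)+O\big(e^{-\beta|M|}(1-\omega_J)\big)=\varrho(M)+O(\Lambda).$$
Now (13) proves part 1. ∎

By conditioning, Proposition 6 remains true after any independent vector is added to $W$.

## 5. The upper bound in Theorem 2

Let $\xi_i=X_i-\mu$. Both $\xi_i$ and $-\xi_i$ are regular. Let $(N_i)$ be the multinomial resampling counts, and define the smoothed bootstrap estimate
$$\Psi(X)=\mathbb E\Big[f\Big(n^{-1/2}\sum_i(N_i-1)\xi_i\Big)\Bigm|X\Big].$$
This does not depend on $\mu$, because $\sum_i(N_i-1)=0$.

### Bias

For a weight vector $a$, put $\phi(a)=\mathbb Ef(n^{-1/2}\sum a_i\xi_i)$. Say that $a$ is *good at $i$* if, among the other weights, at least $n/10$ equal $1$ or at least $n/10$ equal $-1$. In that case part 2 of Proposition 6 applies to
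$$y\mapsto\mathbb Ef\Big(y+n^{-1/2}\sum_{l\ne i}a_l\xi_l\Big).$$

*Poissonization.* Throw balls independently and uniformly into $n$ cells. Let $N^{(k)}$ be the counts after $k$ throws, and put $b_k=\mathbb E\phi(N^{(k)}-\mathbf 1)$. Thus $\mathbb E\Psi=b_n$.

For $k\le3n/2$, the expected number of empty cells is at least $n/5$. By McDiarmid's inequality, $N^{(k)}-\mathbf 1$ is good at every index, except with probability $Ce^{-cn}$.

The next throw increases one weight $a_i$ by $1$. Since $\xi_i$ is centered, the second-derivative bound shows that $\phi$ changes by at most $C(1+a_i^2)L/n$. The weight in a uniformly chosen cell has bounded second moment. Hence $|b_{k+1}-b_k|\lesssim L/n$.

For $K\sim\mathrm{Poisson}(n)$, it follows that $|b_n-\mathbb Eb_K|\lesssim L/\sqrt n$. Also $\mathbb Eb_K=\mathbb E\phi(a)$, where the $a_i+1$ are i.i.d. Poisson$(1)$.

*Replacement.* Replace these weights by $1$, one at a time. At each step the weight vector is good at the current index, except with probability $Ce^{-cn}$. Indeed, either $n/10$ weights have already been replaced, or about $9n/10$ or more remain, each equal to $-1$ with probability $1/e$.

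Since $\mathbb Ea_i^2=\mathbb Ea_i^3=1$, the vectors $a_i\xi_i$ and $\xi_i$ have the same moments through order three. This is the matching exploited in [9]. By the fourth-derivative bound, each replacement costs at most $CL\beta^2/n^2$. The total cost is $CL/\sqrt n$.

Part 1 of Proposition 6 compares $\phi(\mathbf 1)$ with $F_P(t)$. We conclude that
$$|\mathbb E\Psi-F_P(t)|\lesssim L/\sqrt n.\tag{15}$$

### Concentration

Let $\mathcal G$ be the set of samples in $([-1,1]^p)^n$ whose centered empirical law is regular. As in [3], this requires only entrywise accuracy of the sample covariance. Hoeffding's inequality gives
$$\mathbb P(X\notin\mathcal G)\le Cp^2e^{-cn}\le Ce^{-c'n}.$$
On $\mathcal G$, Proposition 6 applied to the empirical law gives
$$|\hat F^{\rm E}(t)-\Psi(X)|\lesssim L/\sqrt n.\tag{16}$$

Let $x,x'\in\mathcal G$ differ in $k$ observations. For a uniform index $I$, put $U=x_I-\bar x$ and $U'=x'_I-\bar x'$. These vectors are regular, and $\mathbb E\|U-U'\|_\infty\le4k/n$.

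In the bootstrap sum, replace the $n$ independent copies of $U$ by copies of $U'$, one at a time. At least $(n-1)/2$ of the other summands always share a regular law. So the average $\psi$ of $f$ over those other summands satisfies the second-derivative bound, which gives
$$\big|\psi(U/\sqrt n)-\psi(U'/\sqrt n)-D\psi(0)[U-U']/\sqrt n\big|\lesssim(L/n)\,\|U-U'\|_\infty .$$
The linear term has mean zero. Summing over the $n$ replacements,
$$|\Psi(x)-\Psi(x')|\lesssim kL/n .$$

Thus $\Psi$ is $CL/n$-Lipschitz on $\mathcal G$ for the Hamming metric. Extend it to a $[0,1]$-valued function $\tilde\Psi$ on all samples with the same Lipschitz constant. McDiarmid's inequality gives
$$\mathbb P\big(|\tilde\Psi-\mathbb E\tilde\Psi|>CuL/\sqrt n\big)\le2e^{-u^2}.$$
Also $|\mathbb E\tilde\Psi-\mathbb E\Psi|\le\mathbb P(X\notin\mathcal G)$. With (15) and (16), this proves the tail bound of Theorem 2.

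Integrating the tail bound gives $r(\hat F^{\rm E},\mathcal P_\kappa)\lesssim\min\{1,L/\sqrt n\}$. For $p\ge n$ we have $L\le2\log p$, so this matches the lower bound of Section 2.2. ∎
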